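\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{clm}{Claim}
\newtheorem{cor}{Corollary}

\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}_{\rm area}}
\newcommand{\G}{\mathcal G}
\newcommand{\us}{\underline{s}}

\begin{document}

\title[The sharp growth gap on surfaces]{The sharp growth gap for area-preserving diffeomorphisms of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the derivatives of the iterates of an area-preserving surface diffeomorphism can grow when it has no hyperbolic periodic point. In class $C^r$, $1<r\le2$, the largest possible order of $\log\|Df^n\|$ is
$n\big(\frac{r+1}{2r}\big)^{\log^*n}$, where $\log^*$ is the iterated logarithm. Even in class $C^\infty$ there are pseudo-rotations of the disc with $\log\|Df^n\|\ge c\,n\,2^{-\log^*n}$. Thus the polynomial bound of Polterovich and Sodin has no analogue on surfaces, and the tower of exponentials in the estimate of Avila, Fayad, Le Calvez, Xu and Zhang cannot be removed.
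\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Sigma$ be a closed oriented Riemannian surface. For $1<r\le\infty$, let $\Diff^r(\Sigma)$ be the group of $C^r$ diffeomorphisms that preserve the area form. Non-integer $r$ refers to the H\"older scale. The \emph{growth sequence} of a diffeomorphism $f$ is
\[
\Gamma_n(f)=\max\{\|Df^n\|_\infty,\|Df^{-n}\|_\infty\}.
\]
For an area-preserving map of a surface the two norms are equal. The sequence is submultiplicative, and its order of growth is an invariant of smooth conjugacy, whose study was proposed in \cite{DG}. A hyperbolic periodic point makes $\Gamma_n(f)$ grow exponentially. The \emph{growth gap} problem asks how large $\Gamma_n(f)$ can be when there is no such point, and how the answer depends on the smoothness of $f$.

On the interval the gap is wide, and it narrows as the smoothness decreases.

\begin{thm}[\cite{PS,B}]\label{T:interval}
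Let $f$ be an increasing $C^r$ diffeomorphism of $[0,1]$ without hyperbolic fixed points. If $r=2$, then $\Gamma_n(f)=O(n^2)$. If $1<r<2$, then $\log\Gamma_n(f)=O(n^{2-r})$.
\end{thm}

Buhovski and Muraviev \cite{BM} extended these bounds to general moduli of continuity of the derivative, and Watanabe \cite{W} treated the circle.

On a surface, Katok's closing lemma \cite{K} shows that a map in $\Diff^r(\Sigma)$ without hyperbolic periodic points has subexponential growth. Avila, Fayad, Le Calvez, Xu and Zhang made this effective.

\begin{thm}[{\cite[Theorem C]{AFLXZ}}]\label{T:AFLXZ}
Let $f\in\Diff^2(\Sigma)$ have no hyperbolic periodic point. There are $\theta<1$ and $H$ such that $\log\Gamma_{n_k}(f)\le\theta^kn_k$ for every sequence with $n_0\ge H$ and $n_{k+1}\ge H^{n_k}$.
\end{thm}

Let $\log^*n$ be the number of times the logarithm must be applied to $n$ to obtain a number that is at most $1$. By submultiplicativity, Theorem~\ref{T:AFLXZ} gives $\log\Gamma_n(f)=O(n\,\theta^{\log^*n})$. This is barely better than the trivial estimate, and is very far from Theorem~\ref{T:interval}. The authors of \cite{AFLXZ} asked whether a dichotomy like that of \cite{PS} holds on the disc. In particular they asked for a polynomial bound for \emph{pseudo-rotations}, the area-preserving diffeomorphisms of the disc that fix the centre and have no other periodic point. The question is repeated in \cite[\S3.2]{FK}.

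We show that the iterated logarithm describes the true size of the gap, and for $r\le2$ we find the exact base. Put
\[
\theta_r=\frac{r+1}{2r}\quad(1<r<\infty),\qquad \theta_\infty=\frac12 .
\]
Our first result is the upper bound.

\begin{thm}\label{T:gap}
Let $1<r\le2$, and let $f\in\Diff^r(\Sigma)$ have no hyperbolic periodic point. Then for all $n\ge1$,
\[
\log\Gamma_n(f)\le C(f)\,n\,\theta_r^{\,\log^*n}.
\]
\end{thm}

The second result shows that it is attained, and that nearly exponential growth persists in class $C^\infty$.

\begin{thm}\label{T:sharp}
For every $1<r\le\infty$ there are a $C^r$ pseudo-rotation $f$ of the disc, equal to a rigid rotation near the centre and near the boundary, and a constant $c>0$ such that for all $n\ge1$,
\[
\log\Gamma_n(f)\ge c\,n\,\theta_r^{\,\log^*n}.
\]
On every $\Sigma$ there is a map in $\Diff^r(\Sigma)$ without hyperbolic periodic points that satisfies the same inequality.
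\end{thm}

\begin{cor}
On every $\Sigma$, the largest order of growth of $\log\Gamma_n(f)$ among maps $f\in\Diff^r(\Sigma)$ without hyperbolic periodic points is exactly $n\,\theta_r^{\log^*n}$ if $1<r\le2$. In class $C^2$ it is $n\,(3/4)^{\log^*n}$. For $2<r\le\infty$ it lies between $n\,\theta_r^{\log^*n}$ and $n\,(3/4)^{\log^*n}$.
\end{cor}

We do not determine the optimal base for $r>2$. The $C^\infty$ example nevertheless answers the question of \cite{AFLXZ,FK} about a polynomial bound in the negative: its growth eventually exceeds $\exp(n/\log\log\cdots\log n)$, for any fixed number of logarithms. The recent constructions of pseudo-rotations in \cite{LWY,WY} concern rigidity in regularity below $C^2$.

The number $\theta_r$ has the following informal meaning. Suppose that a map stretches a box by a factor $\Lambda$ and then undoes the stretching. At the turning point insert a bump of height $1/\Lambda$, which is about the most one can do without closing up an orbit. If the bump has bounded $C^r$ norm, its slope is at most $\Lambda^{1/r-1}$. The round trip then expands by $\Lambda^{1+1/r}$, instead of the ideal $\Lambda^2$. This loss has to be paid only once each time the time scale is exponentiated.

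The proof of Theorem~\ref{T:gap} follows the plan of \cite{AFLXZ}: a finite-time version of Katok's lemma (see also \cite{CP}) is applied along a tower of time scales. The new point is a selection of times, in the spirit of the Pliss lemma, that loses nothing in the constant. Theorem~\ref{T:sharp} is proved by successive conjugations \cite{AK}, supported on towers of a fixed irrational rotation as in \cite{R}. The amplification of small perturbations by hyperbolic stretching is familiar from \cite{T}, and localization by commutators from the theory of distortion elements \cite{CF}. Here they are combined so that each step reproduces the stretching needed for the next one, while the map remains conjugate to a rotation.

\section{Growth gap: proof of Theorem \ref{T:gap}}

Put $\beta=r-1$ and $\gamma=1+2/\beta$, so that $\theta_r=\gamma/(\gamma+1)$. For a real sequence $s_0,\dots,s_L$ define the future minimum and the future drop by
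\[
\us_j=\min_{k\ge j}s_k,\qquad h_j=s_j-\us_j .
\]

\begin{lem}\label{L:times}
Let $0<\kappa\le1$. Suppose that $s_0=0$, that all increments $s_{j+1}-s_j$ lie in $[-1-\kappa,1-\kappa]$, and that $s_L\ge(\theta_r+2\kappa)L$. Then there is a set $G$ of at least $2\kappa L$ indices such that $h_i=0$ for $i\in G$, and
\[
\min\{\us_j-s_i,\ s_{i'}-\us_j\}\ge\gamma h_j-1
\]
whenever $i,i'\in G$ and $i\le j\le i'$.
\end{lem}

\begin{proof}
Call a real number $y$ \emph{shaded} if $|y-\us_j|<\gamma h_j$ for some $j$. The indices with $h_j>0$ form runs of consecutive integers. On a run $\us_j$ is constant, so the run shades an interval of length $2\gamma\max h_j$. This maximum is at most the sum of $(s_j-s_{j+1})_+$ over the run. Hence the shaded set has measure at most
\[
2\gamma\sum_j(s_j-s_{j+1})_+=\gamma\Big(\sum_j|s_{j+1}-s_j|-s_L\Big)\le\gamma(1-\theta_r)L=\theta_rL .
\]
The unshaded $y\in(0,s_L)$ therefore form a set of measure at least $2\kappa L$. For such $y$, let $i=i(y)$ be the last index with $\us_i\le y$. Then $i<L$ and $\us_i<\us_{i+1}$, so
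\[
h_i=0,\qquad s_i\le y<s_{i+1}\le s_i+1 .
\]
Thus the set $G$ of all indices $i(y)$ has at least $2\kappa L$ elements.

If $i=i(y)<j\le i'=i(y')$, then $y<\us_j\le y'$. Since $y$ and $y'$ are unshaded, $\us_j-y$ and $y'-\us_j$ are both at least $\gamma h_j$. Now use $s_i\le y$ and $s_{i'}>y'-1$. For $j=i$ the inequality is immediate.
\end{proof}

\begin{lem}\label{L:closing}
Let $f\in\Diff^r(\Sigma)$, $1<r\le2$. There is $C_0\ge1$ with the following property. If $\lambda\ge1$, and $m\ge1$, $L\ge e^{C_0m}$ are integers with
\[
\log\Gamma_m(f)\le\lambda,\qquad \log\Gamma_{mL}(f)\ge\Big(\theta_r+\frac3m\Big)\lambda L,
\]
then $f$ has a hyperbolic periodic point.
\end{lem}

\begin{proof}
In this proof $C$ denotes constants that depend only on $f$ and $r$. The second hypothesis forces $\lambda\le Cm$. Put
\[
F=f^m,\qquad \kappa=1/m,\qquad \rho=e^{-C_1m},
\]
where $C_1$ will be chosen large.

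Take a unit vector that is stretched by $DF^L$ by the factor $\Gamma_{mL}(f)$. Let $(x_j,u_j)$ be its orbit in the unit tangent bundle. In the positive orthonormal frames $(u_j,u_j^\perp)$, the derivative $DF(x_j)$ has the matrix
\[
M_j=\begin{pmatrix}e^{g_j}&b_j\\0&e^{-g_j}\end{pmatrix},\qquad |g_j|\le\lambda,\quad|b_j|\le e^\lambda .
\]
Lemma~\ref{L:times} applies to $s_j=\sum_{i<j}(g_i/\lambda-\kappa)$. If $C_0$ is large in terms of $C_1$, the pigeonhole principle gives $i<i'$ in $G$ such that $(x_i,u_i)$ and $(x_{i'},u_{i'})$ are $\rho^2$-close. Shift the indices so that $i=0$ and $i'=p$. For $0\le j\le p$ put
\[
\tau_j=\min\{\us_j-s_0,\ s_p-\us_j\}.
\]
Then $h_0=h_p=\tau_0=\tau_p=0$, $|h_{j+1}-h_j|\le3$, and
\begin{equation}\label{E:tau}
\tau_j\ge\gamma h_j-1,\qquad |\tau_{j+1}-\tau_j|\le\us_{j+1}-\us_j\le1 .
\end{equation}
Extend $M_j$, $h_j$, $\tau_j$ and the increments of $s_j$ from $0\le j<p$ to $p$-periodic sequences on $\mathbb Z$. Since $s_j\ge s_0$ for $0\le j\le p$, we still have $s_k\ge s_j-h_j$ for all $k\ge j$.

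Let $F_j$ be the map $F$ read in the exponential charts given by our frames at $x_j$ and $x_{j+1}$. For $j=p-1$ use the chart at $x_0$ in place of the chart at $x_p$, and extend periodically. Write $F_j=M_j+N_j$. By the chain rule, on a ball of radius $e^{-Cm}$,
\begin{equation}\label{E:nonlin}
|N_j(0)|\le e^{Cm}d_j,\qquad \|DN_j(z)\|\le e^{Cm}(|z|^\beta+d_j),
\end{equation}
where $d_j=\rho^2$ if $j\equiv-1\pmod p$, and $d_j=0$ otherwise.

We next diagonalize the linear part. The periodic sequence
\[
\sigma_j=-\sum_{k\ge j}b_ke^{-g_k}\exp\Big(-2\sum_{l=j}^{k-1}g_l\Big)
\]
satisfies $M_j(\sigma_j,1)=e^{-g_j}(\sigma_{j+1},1)$. Since $\sum_{l=j}^{k-1}g_l\ge-\lambda h_j+\lambda\kappa(k-j)$, the series converges and
\begin{equation}\label{E:angle}
|\sigma_j|\le e^{Cm}e^{2\lambda h_j}.
\end{equation}
Write
\[
z_j=\xi_j(1,0)+\zeta_j(\sigma_j,1),\qquad N_j=N^u_j\,(1,0)+N^s_j\,(\sigma_{j+1},1).
\]
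The equations $z_{j+1}=F_j(z_j)$ become
\begin{equation}\label{E:fix}
\xi_j=e^{-g_j}\big(\xi_{j+1}-N^u_j(z_j)\big),\qquad \zeta_{j+1}=e^{-g_j}\zeta_j+N^s_j(z_j).
\end{equation}
We regard this as a fixed point problem for $p$-periodic sequences, with the norm $\sup_j\max\{|\xi_j|/\rho^u_j,\ |\zeta_j|/\rho^s_j\}$, where
\[
\rho^u_j=\rho\,e^{\lambda(h_j-\tau_j)},\qquad \rho^s_j=\rho\,e^{-\lambda(h_j+\tau_j)}.
\]
For $0\le j<p$ we have $g_j/\lambda=\kappa+(h_{j+1}-h_j)+(\us_{j+1}-\us_j)$. So \eqref{E:tau} gives
\[
e^{-g_j}\rho^u_{j+1}\le e^{-\lambda\kappa}\rho^u_j,\qquad e^{-g_j}\rho^s_j\le e^{-\lambda\kappa}\rho^s_{j+1}.
\]
The linear part of \eqref{E:fix} thus has norm at most $e^{-\kappa}\le1-\kappa/2$.

On the unit ball, \eqref{E:angle} and \eqref{E:tau} give $|z_j|\le e^{Cm}\rho^u_j\le e^{Cm}\rho$, so \eqref{E:nonlin} applies when $C_1$ is large. Conversely, a term $N_j$ of Euclidean length $t$ contributes at most $e^{Cm}e^{2\lambda h_j}t/\rho^u_j$ to the norm of the right side of \eqref{E:fix}. Therefore the nonlinear part has Lipschitz constant at most
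\[
e^{Cm}\max_je^{2\lambda h_j}\big((\rho^u_j)^\beta+d_j\big)\le e^{Cm}(\rho^\beta+\rho^2).
\]
Here we used $(2+\beta)h_j-\beta\tau_j=\beta(\gamma h_j-\tau_j)\le\beta$ and $h_{p-1}\le3$. Since also $\tau_{p-1}\le1$, its value at zero has norm at most $e^{Cm}\rho$. For large $C_1$ both bounds are less than $\kappa/4$. Then the right side of \eqref{E:fix} is a contraction of the unit ball, and its fixed point is a periodic orbit of $F$.

Suppose that the derivative of $F^p$ at this orbit has an eigenvalue of modulus one. Then the linearization of \eqref{E:fix} has a non-zero bounded complex solution on $\mathbb Z$. By the same estimates, this solution is a fixed point of a linear contraction of the space of bounded sequences, which is impossible. The orbit is hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gap}]
Put $m_0=1$, $\lambda_0=\max\{1,\log\Gamma_1(f)\}$, and
\[
L_k=\lceil e^{C_0m_k}\rceil,\qquad m_{k+1}=m_kL_k,\qquad \lambda_{k+1}=(\theta_r+3/m_k)\lambda_kL_k .
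\]
All $\lambda_k$ are at least $1$, and Lemma~\ref{L:closing} gives $\log\Gamma_{m_k}(f)\le\lambda_k$ by induction. Since $\sum1/m_k<\infty$, we have $\lambda_k\le C\theta_r^km_k$. If $m_{k+1}\le n<m_{k+2}$, submultiplicativity yields
\[
\log\Gamma_n(f)\le\frac n{m_k}\lambda_k+m_k\lambda_0\le C\theta_r^kn+\frac{n\lambda_0}{L_k}\le C'\theta_r^kn .
\]
Finally, $m_{k+1}\le e^{Km_k}$ for a constant $K\ge1$, so $y_k=2Km_k$ satisfies $y_{k+1}\le e^{y_k}$. Hence $\log^*n\le k+O(1)$, and the theorem follows.
\end{proof}

\section{Sharpness: proof of Theorem \ref{T:sharp}}

Fix $1<r\le\infty$, with the convention $1/\infty=0$. We work on the annulus $\mathbb A=[-1,1]\times\mathbb R/\mathbb Z$ with the form $dx\wedge dy$, and pass to the disc at the end. Small rectangles in $\mathbb A$ are identified with rectangles in the plane.

For a rectangle $Q$, let $\G(Q)$ be the group of smooth area-preserving diffeomorphisms with compact support in the interior of $Q$. A \emph{copy} of a map is its conjugate by a translation. A Hamiltonian $G$ generates the vector field $(\partial_yG,-\partial_xG)$. Fix a smooth function $\chi$ supported in $[-\frac12,\frac12]$ and equal to $1$ on $[-\frac14,\frac14]$. Fix also a smooth odd function $\phi$ with
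\[
\phi(t)=t\ \text{ on }[0,1],\qquad 0\le\phi\le2\ \text{ on }[1,2],\qquad \phi=0\ \text{ on }[2,\infty).
\]

Let $\alpha$ be the irrational number whose continued fraction denominators satisfy
\[
q_{k+1}=\lceil e^{\sqrt{q_k}}\rceil q_k+q_{k-1},\qquad q_{-1}=0,\quad q_0=1,
\]
and let $R(x,y)=(x,y+\alpha)$. Let $\eta_k$ be the distance from $q_k\alpha$ to $\mathbb Z$. We recall that $(q_{k+1}+q_k)^{-1}<\eta_k<q_{k+1}^{-1}$, that $\lfloor\eta_{k-1}/\eta_k\rfloor=\lfloor q_{k+1}/q_k\rfloor$, and that $j\alpha$ is at distance at least $\eta_{k-1}$ from $\mathbb Z$ for $0<j<q_k$. Put
\[
M_k=k^2,\qquad B_k=\exp\big((\log q_k)^3\big),\qquad c_k=\frac{\eta_{k-1}}{4M_{k+1}},\qquad \mathcal C_k=[-c_k,c_k]^2 .
\]
When $k$ is fixed we omit it, and a prime indicates the index $k+1$. The symbols $O$ and $o$ refer to $k\to\infty$. They depend only on $r$ and on the order of the derivatives being estimated. Note that $\log q'\sim\sqrt q$, and that $4^k$, $1/c$ and $B^{k^4}$ are all $(q')^{o(1)}$.

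We call $A\in\G(\mathcal C)$ a \emph{$\Lambda$-saddle of order $k$} if there are $E\in SL(2,\mathbb R)$ and a square $D=[-\ell,\ell]^2$ such that $\|E\|\le B$, $1/\ell\le B$, $E(D)\subset\operatorname{int}\mathcal C$, and for $(x,y)\in D$,
\begin{equation}\label{E:saddle}
\begin{aligned}
E^{-1}AE(x,y)&=(\Lambda x,y/\Lambda)&&\text{if }|x|\le\ell/\Lambda,\\
E^{-1}AE(x,y)&\notin D&&\text{otherwise.}
\end{aligned}
\end{equation}

A \emph{stage of order $k$} consists of the following data.
\begin{enumerate}
\item[(a)] A rectangle $Q=[-c,c]\times I$, where $I$ is an arc of length $\eta_{k-1}$. It is a stack of $2M'$ translates of $\mathcal C$, called \emph{cells}. The rectangles $R^jQ$, $0\le j<q$, have disjoint interiors.
\item[(b)] A $\Lambda$-saddle $A$ of order $k$, where
\[
\log\Lambda=\frac{\varepsilon q}{2M},\qquad 4^{-k}\le\varepsilon\le1 .
\]
We write $\hat A\in\G(Q)$ for the product of its copies in all the cells.
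\item[(c)] Integers $0=t_0<t_1<\dots<t_{2M}<q$ with $t_1\le q/M$.
\item[(d)] A smooth area-preserving diffeomorphism $H$ of $\mathbb A$, equal to the identity for $|x|\ge\frac12$, such that on $Q$,
\[
HR^{t_i}=P_i\quad(i\text{ even}),\qquad HR^{t_i}=P_i\hat A\quad(i\text{ odd}),
\]
where the maps $P_i$ are affine and $\|DP_i\|\le B$.
\end{enumerate}
Thus, up to affine maps, $HRH^{-1}$ applies $\hat A$ and $\hat A^{-1}$ alternately along the tower, $M$ times each. The number $\varepsilon$ measures the rate of this stretching. For large $k$ we have $q^{3/4}\le\log\Lambda\le q/2$.

We first build a saddle of order $k+1$ out of shears. Put
\[
\sigma=(q')^{-k},\qquad b=(q')^{-3}.
\]
Let $u,J\in\G(\mathcal C')$ be the time-one maps of the Hamiltonians
\[
\tfrac12\sigma y^2\,\chi(x/c')\chi(y/c')\qquad\text{and}\qquad\sigma y\,\chi(x/c')\chi(y/c').
\]
On $\frac18\mathcal C'$ they equal $U(x,y)=(x+\sigma y,y)$ and the translation by $(\sigma,0)$, respectively. For each fixed $s$,
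\begin{equation}\label{E:u}
\|u^{\pm1}-\id\|_{C^s}+\|J^{\pm1}-\id\|_{C^s}\le(q')^{-k+O(1)}.
\end{equation}

\begin{lem}\label{L:model}
Let $k$ be large and $1/B'\le a\le\sigma b$. Put
\[
S(x,y)=\big(x,\,y+b\,\phi(x/a)\big),\qquad w=J^{-1}S^{1-M}J\,(uS)^{M-1},
\]
and define $\nu>1$ by $\nu+\nu^{-1}=2+\sigma b/a$. Then $w\in\G(\mathcal C')$, and for $1\le N\le q'/M$ the map $w^N$ is a $\nu^{N(M-1)}$-saddle of order $k+1$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{E:word}
w=J^{-1}\,(S^{1-M}JS^{M-1})\,(S^{1-M}uS^{M-1})\cdots(S^{-2}uS^{2})(S^{-1}uS).
\end{equation}
The maps $u,J$ are supported in $\frac12\mathcal C'$, and $S^i$ moves points by at most $2Mb<c'/4$ for $|i|\le M$. So every factor belongs to $\G(\mathcal C')$.

Consider first the model map $US$. Put $K=\sigma b/a\ge1$. In the coordinates $X=x/a$, $Y=\sigma y/a$, its orbits satisfy
\[
Y_{j+1}=Y_j+K\phi(X_j),\qquad X_{j+1}=X_j+Y_{j+1}.
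\]
Introduce linear coordinates $(\xi,\zeta)$ by
\[
(X,Y)=\xi\,(1,\,1-\nu^{-1})+\zeta\,(-1,\,\nu-1).
\]
On $\{|X|\le1\}$ the map is $(\xi,\zeta)\mapsto(\nu\xi,\zeta/\nu)$. Let $D_0=\{|\xi|,|\zeta|\le\frac14\}$. On $D_0$ we have $|X|\le\frac12$ and $|Y|\le K$.

Take an orbit starting in $D_0$, and let $n=N(M-1)$. If $|X_j|\le1$ for all $j<n$, its $n$-th point is $(\nu^n\xi,\nu^{-n}\zeta)$. This is always the case when $|\xi|\le\nu^{-n}/4$. Otherwise let $j<n$ be the first index with $|X_j|>1$. By symmetry we may suppose that $X_j>1$. Then $Y_j=X_j-X_{j-1}>0$. The region $\{X>1,\ Y>0\}$ is forward invariant and disjoint from $D_0$, so the orbit never returns to $D_0$. In all cases, the $n$-th point lies in $D_0$ only if $|\xi|\le\nu^{-n}/4$.

The linear map $(\xi,\zeta)\mapsto(x,y)$ has entries at most $3b$ in absolute value, and determinant $\Delta=a^2(\nu-\nu^{-1})/\sigma\in[ab,3ab]$. Divide it by $\sqrt\Delta$ to obtain $E'$, and put $\ell'=\sqrt\Delta/4$. Then $\|E'\|$ and $1/\ell'$ are at most $1/a\le B'$, and we have proved \eqref{E:saddle} for $(US)^n$.

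It remains to compare $w$ with the model. For $j\le n\le q'$, an orbit starting in $D_0$ satisfies $|Y_j|\le K(1+2j)$. Hence
\[
|y_j|\le3bq'\le c'/8,\qquad |x_j|\le a+3\sigma b(q')^2\le\sigma/2 .
\]
At such points $u=U$. Also, $J$ carries them into $\{x\ge\sigma/2\}$, where $S=\id$, so $J^{-1}S^{1-M}J$ fixes them. Therefore $w^N=(US)^n$ on $D_0$.
\end{proof}

The next lemma is the main step. The saddle of one stage is used to turn a $C^r$-small perturbation into the strong shear $S$.

\begin{lem}\label{L:step}
Let $k$ be large. For every stage of order $k$ there is a stage of order $k+1$ such that $H'=Hh$, where $h$ moves points by at most $2/q$, and
\begin{equation}\label{E:eps}
\varepsilon'=\theta_r\,\varepsilon\,\big(1+O(k^{-2})\big).
\end{equation}
Moreover $H'R(H')^{-1}=g\circ HRH^{-1}$, where for every fixed finite $s\le r$,
\begin{equation}\label{E:g}
\|g-\id\|_{C^s}\le(q')^{-1+o(1)}.
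\end{equation}
\end{lem}

\begin{proof}
Put $\delta=k^{-2}$ and $\mu=4B$, and consider the thin rectangles
\begin{align*}
Z&=\{|x|\le c/(2\mu^2),\ |y|\le(1-2\delta)c\},\\
Z_0&=\{|x|\le c/(2\mu^2),\ |y|\le(1-3\delta)c\}.
\end{align*}
We begin by compressing almost the whole vertical axis of a cell into the stable segment of the saddle.

\begin{clm}\label{Cl:T}
There is $T\in\G(\mathcal C)$, supported in $(1-\delta)\mathcal C$, such that $T(x,y)=E(\mu x,y/\mu)$ on $Z$, and $\|T^{\pm1}\|_{C^s}\le(q')^{o(1)}$ for every fixed $s$.
\end{clm}

\begin{proof}
Cut off quadratic Hamiltonians by a function that equals $1$ on $(1-2\delta)\mathcal C$, is supported in $(1-\delta)\mathcal C$, and has derivatives of order $j$ of size $O((\delta c)^{-j})$. First apply the flow of the cut-off of $xy$ for time $\log\mu$. It acts linearly on $Z$ and sends it into $\mu^{-1}\mathcal C$.

Next write $E$ as a product of a rotation, a positive diagonal matrix and a rotation, and apply the three corresponding cut-off flows. The trajectories of $\mu^{-1}\mathcal C$ stay within distance $\sqrt2\,cB/\mu<c/2$ of the origin, so they are not affected by the cut-off.

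The total time is $O(\log B)$, and the vector fields have Lipschitz constants $O(\delta^{-2})$. Gronwall's inequality gives
\[
\|T^{\pm1}\|_{C^s}\le c^{-s}\exp\big(O(\delta^{-2}\log B)\big)=(q')^{o(1)}.\qedhere
\]
\end{proof}

Set
\[
\rho=\Lambda^{-1/r}\ \text{ if }r<\infty,\qquad \rho=1/q'\ \text{ if }r=\infty,\qquad a=\frac{\rho}{\mu\Lambda}.
\]
For large $k$ we have $1/\Lambda\le\rho\le1/q'\le\ell/2$, and
\[
\log(1/a)=(1+1/r)\log\Lambda+O(\sqrt q).
\]
Since $q^{3/4}\le\log\Lambda\le q/2$ and $\log(1/\sigma b)=O(k\sqrt q)$, it follows that $1/B'\le a\le\sigma b$. Let $S$, $w$, $\nu$ be given by Lemma~\ref{L:model} for this $a$. Then
\begin{equation}\label{E:nu}
\log\nu=(1+1/r)\log\Lambda\cdot\big(1+O(k^{-2})\big).
\end{equation}

\begin{clm}\label{Cl:V}
There is $V\in\G(\mathcal C)$ such that, for $|n|\le M$ and every fixed finite $s\le r$,
\[
\|V^n-\id\|_{C^s}\le(q')^{-3+o(1)},
\]
and the map $v=(AT)^{-1}V(AT)\in\G(\mathcal C)$ satisfies $v^n=S^n$ on $Z_0$.
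\end{clm}

\begin{proof}
Put $\tilde b=b/(\mu\Lambda)$ and $\Phi(t)=\int_{-\infty}^t\phi$. The function $\Phi$ has compact support, because $\phi$ is odd. Let $\tilde V$ be the time-one map of the Hamiltonian
\[
-\tilde b\,\rho\,\Phi(x/\rho)\,\chi(y/\ell),
\]
and put $V=E\tilde VE^{-1}$. The map $\tilde V$ is supported in $D$. On $\{|y|\le\ell/4\}$ its vector field is $(0,\tilde b\,\phi(x/\rho))$.

After rescaling the plane by $1/\rho$, all derivatives of the vector field are $O(\tilde b/\rho)$, and $M\tilde b/\rho\le1$. Hence
\[
\|\tilde V^n-\id\|_{C^s}=O(M\tilde b\rho^{-s})
\]
for all integers $s$, and by interpolation for all real $s\ge0$. For fixed $s\le r$ and large $k$ we have $\rho^{-s}\le\Lambda$. Conjugation by $E$ costs a factor $(q')^{o(1)}$. This proves the estimate.

Let $z=(x,y)\in Z_0$. Then $S^tz\in Z$ for $|t|\le M$, where $S^t$ denotes the shear with amplitude $tb$. Also $E^{-1}T(Z)\subset\mu^{-1}\mathcal C\subset\frac14D$. If $|x|\le\ell/(\mu\Lambda)$, then by \eqref{E:saddle} the map $E^{-1}AT$ equals
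\[
(x,y)\mapsto\big(\mu\Lambda x,\ y/(\mu\Lambda)\big)
\]
along the segment $\{S^tz:|t|\le M\}$. It carries this segment to a trajectory of the flow of $\tilde V$, with the same time parameter. So $v^nz=S^nz$.

If $|x|>\ell/(\mu\Lambda)$, then $E^{-1}ATz\notin D$ by \eqref{E:saddle}, so $v^nz=z$. In this case $|x|>2a$, so $S^nz=z$ as well.
\end{proof}

The return map $\tau=R^q$ is a vertical translation by $\pm\eta$. Tile the strip $\{|x|\le c'\}$ of the plane by \emph{boxes} $Q'_n=\tau^nQ'_0$ of height $\eta$. Each box is a stack of $2M_{k+2}$ translates of $\mathcal C'$. We write $\hat w_n\in\G(Q'_n)$ for the product of the copies of $w$ in these translates.

Number the cells of $Q$ by $1,\dots,2M'$ in the direction of $\tau$. Put
\begin{equation}\label{E:N}
N=\Big\lfloor\frac{2c(1-4\delta)}{\eta}\Big\rfloor=\frac{q'}{2M'q}\big(1+O(k^{-2})\big).
\end{equation}
In each cell choose $N+2$ consecutive boxes lying in the translate of $Z_0$. Call the middle $N$ of them \emph{active}. Index the boxes so that $Q'_0$ is the first chosen box of the first cell. Put $n_0=0$, and for $1\le i\le2M'$ let $Q'_{n_i}$ be the last chosen box of the $i$-th cell.

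We now define $\gamma_0,\dots,\gamma_{2M}\in\G(Q)$, one cell at a time. In a given cell, write $v$ for its copy of the map from Claim~\ref{Cl:V}. Write $\hat u$ and $\hat J$ for the products of the copies of $u$ and $J$ in all the translates of $\mathcal C'$ that make up its active boxes. In a cell of odd number, the list $\gamma_0,\dots,\gamma_{2M}$ is
\[
\id,\ v,\ \hat u,\ v,\ \hat u,\ \dots,\ v,\ \hat J\hat u,\ v^{1-M},\ \hat J^{-1},
\]
where the entry $v$ occurs $M-1$ times. In a cell of even number, reverse the list and invert each entry. In both cases the entries of odd index are powers of $v$, and the entries of even index are supported in the active boxes.

\begin{clm}\label{Cl:W}
The product $W=\gamma_{2M}\cdots\gamma_0$ equals $\hat w_n$ on each active box $Q'_n$ of an odd cell, and $\hat w_n^{-1}$ on each active box of an even cell. It is the identity elsewhere.
\end{clm}

\begin{proof}
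In an odd cell, $W=\hat J^{-1}v^{1-M}\hat J(\hat uv)^{M-1}$. Expand this as in \eqref{E:word}. The conjugate $v^{-i}\hat uv^i$ depends only on the restriction of $v^{-i}$ to the support of $\hat u$. By Claim~\ref{Cl:V} it equals $S^{-i}\hat uS^i$, and the same holds for $\hat J$. Since $S$ commutes with vertical translations, each factor is the product of the copies of the corresponding factor in \eqref{E:word}. In an even cell the word is the inverse one.
\end{proof}

Define integers $e(n)$ as follows. Put $e(n)=0$ for $n\le0$. Let $e(n+1)-e(n)$ be $1$ if $Q'_n$ is active in an odd cell, $-1$ if it is active in an even cell, and $0$ otherwise. Then $e(n_i)=N$ for odd $i$, $e(n_i)=0$ for even $i$, and $e(n)=0$ for $n\ge n_{2M'}$. Put
\[
\Psi=\prod_n\hat w_n^{\,e(n)}\in\G(Q).
\]
By Claim~\ref{Cl:W},
\begin{equation}\label{E:cob}
\tau\,W\Psi\,\tau^{-1}=\Psi .
\end{equation}
Let $\hat T\in\G(Q)$ be the product of the copies of $T$ in all cells. With $t_{2M+1}=q$, put
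\[
\Theta_j=\hat T\gamma_i\cdots\gamma_0\Psi\qquad(t_i\le j<t_{i+1}).
\]
Define $h=R^j\Theta_jR^{-j}$ on $R^jQ$ for $0\le j<q$, and $h=\id$ elsewhere. This is a smooth area-preserving diffeomorphism. It moves points by at most $\operatorname{diam}Q\le2/q$. Put $H'=Hh$.

\smallskip
\emph{The size of the perturbation.} We have $g=H(hRh^{-1}R^{-1})H^{-1}$. Since $\eta<\delta c$, the map $\tau\hat T\tau^{-1}$ is supported in $Q$. By \eqref{E:cob}, so is
\[
\tau\Theta_{q-1}\tau^{-1}=\tau\hat T\tau^{-1}\Psi .
\]
Consequently $hRh^{-1}R^{-1}$ is the identity outside the tower. It equals $R^j\Theta_j\Theta_{j-1}^{-1}R^{-j}$ on $R^jQ$ for $0<j<q$, and on $Q$ it equals
\[
\Theta_0\,(\tau\Theta_{q-1}\tau^{-1})^{-1}=(\hat T\gamma_0\hat T^{-1})(\hat T\tau\hat T^{-1}\tau^{-1}).
\]
By (d), $g$ is therefore supported in the sets $P_i(Q)$, and $P_i^{-1}gP_i$ equals
\[
\begin{cases}
(\hat T\gamma_0\hat T^{-1})(\hat T\tau\hat T^{-1}\tau^{-1}),&i=0,\\
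\hat T\gamma_i\hat T^{-1},&i>0\text{ even},\\
(\hat A\hat T)\gamma_i(\hat A\hat T)^{-1},&i\text{ odd}.
\end{cases}
\]
For even $i$, the map $\hat T\gamma_i\hat T^{-1}$ is $(q')^{-k+O(1)}$-close to the identity in $C^s$, by \eqref{E:u} and Claim~\ref{Cl:T}. The commutator $\hat T\tau\hat T^{-1}\tau^{-1}$ is $\eta\,(q')^{o(1)}$-close to the identity, again by Claim~\ref{Cl:T}. For odd $i$ we have, in each cell, a copy of $V^n$ with $|n|\le M$, and Claim~\ref{Cl:V} applies. Conjugation by $P_i$ and summation over the $O(k^2)$ values of $i$ cost a factor $(q')^{o(1)}$. This proves \eqref{E:g}.

\smallskip
\emph{The new stage.} Take
\[
Q'=Q'_0,\qquad A'=w^N,\qquad t'_i=qn_i .
\]
By \eqref{E:N} and Lemma~\ref{L:model}, $A'$ is a saddle of order $k+1$. By \eqref{E:nu} and \eqref{E:N},
\[
\log\Lambda'=N(M-1)\log\nu=\frac{q'}{2M'}\cdot\frac{1+1/r}{2}\,\varepsilon\,\big(1+O(k^{-2})\big).
\]
This is \eqref{E:eps}. Since $\frac12\le\theta_r<1$, it also gives $4^{-k-1}\le\varepsilon'\le1$ for large $k$. So (a) and (b) hold.

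The boxes $Q'_0,\dots,Q'_{n_{2M'}}$ lie in $Q$, so $n_{2M'}<\lfloor\eta_{k-1}/\eta_k\rfloor$ and $t'_{2M'}<q'$. Also $t'_1=(N+1)q\le q'/M'$ by \eqref{E:N}. This is (c).

Finally, $\gamma_0$ is the identity on the inactive box $Q'_{n_i}$. Hence on $Q'$,
\[
H'R^{t'_i}=P_0\hat T\gamma_0\Psi\tau^{n_i}=(P_0\hat T\tau^{n_i})\,\hat w_0^{\,e(n_i)}.
\]
The map $P'_i=P_0\hat T\tau^{n_i}$ is affine on $Q'$ by Claim~\ref{Cl:T}, and $\|DP'_i\|\le\mu B^2\le B'$. The factor $\hat w_0^{\,e(n_i)}$ is $\hat A'$ for odd $i$ and the identity for even $i$. This is (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
We first need one stage of large order. Apply Lemma~\ref{L:model} for a large $k$, with $a=\sigma b$ and $N=\lfloor q'/(4MM')\rfloor$. Then $\nu=(3+\sqrt5)/2$, and $A'=w^N$ is a saddle of order $k+1$ with $\varepsilon'=\frac12\log\nu+o(1)\in[\frac14,1]$. Choose any $Q'$ as in (a), and put $t'_i=i$. Let $H'$ be $R^i\hat A'R^{-i}$ on $R^iQ'$ for odd $i<2M'$, and the identity elsewhere. This is a stage of order $k+1$.

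Lemma~\ref{L:step} now gives stages of all higher orders. We restore the index $k$, and put $f_k=H_kRH_k^{-1}$. By \eqref{E:eps},
\begin{equation}\label{E:rate}
\varepsilon_k\ge\mathrm{const}\cdot\theta_r^k .
\end{equation}

\emph{Convergence.} We have $f_{k+1}-f_k=(g_k-\id)\circ f_k$. By \eqref{E:g}, $\sum_k\|g_k-\id\|_{C^s}<\infty$ for all finite $s\le r$. In particular the $f_k$ are bounded in $C^1$. The standard composition inequality then gives, for $s\ge1$,
\[
\|f_{k+1}-f_k\|_{C^s}\le C_s\|g_k-\id\|_{C^s}\,(1+\|f_k\|_{C^s}).
\]
So the $f_k$ are bounded in $C^s$ and converge in $C^s$. Their inverses are bounded in $C^1$, because they preserve area. The limit $f$ is thus an area-preserving $C^r$ diffeomorphism. It equals $R$ for $|x|\ge\frac12$, and $\|f-f_k\|_{C^1}\le q_{k+1}^{-1/2}$ for large $k$.

\emph{Absence of periodic points.} Since $H_{k+1}^{-1}=h_k^{-1}H_k^{-1}$ and $h_k$ moves points by at most $2/q_k$, the maps $H_k^{-1}$ converge uniformly to a continuous map $\pi$. Passing to the limit in $H_k^{-1}f_k=RH_k^{-1}$ gives $\pi f=R\pi$. As $R$ has no periodic point, neither has $f$.

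\emph{Growth.} By (d), $f_k^{t_1}=P_1\hat A_kP_0^{-1}$ on $P_0(Q_k)$. Hence
\[
\log\Gamma_{t_1}(f_k)\ge\log\Lambda_k-2\log B_k .
\]
Let $q_{k-2}<n\le q_{k-1}$. By submultiplicativity,
\[
\log\Gamma_{t_1}(f_k)\le\frac{t_1}n\log\Gamma_n(f_k)+Cn,
\]
with $C$ independent of $k$. Both $n$ and $\log B_k$ are $o(\log\Lambda_k)$, and $t_1\le q_k/M_k$. So for large $k$,
\[
\log\Gamma_n(f_k)\ge\varepsilon_kn/4 .
\]
The maps $f_k$ are bounded in $C^{1+\beta}$, where $\beta=\min\{r-1,1\}$. Therefore
\[
\|Df^n-Df_k^n\|_\infty\le e^{Cn}q_{k+1}^{-\beta/2},
\]
which tends to zero because $\log q_{k+1}\sim\sqrt{q_k}$ is much larger than $q_{k-1}$. Since $\varepsilon_kn\to\infty$, we conclude that $\log\Gamma_n(f)\ge\varepsilon_kn/5$ for large $k$.

The numbers $y_k=\frac14\log q_k$ eventually satisfy $y_{k+1}\ge e^{y_k}$. Hence $k\le\log^*n+O(1)$. With \eqref{E:rate}, this gives the required inequality for large $n$.

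\emph{The disc and other surfaces.} Send $(x,y)\in\mathbb A$ to the point of the unit disc with polar angle $2\pi y$ and squared radius $(x+2)/4$. This embedding multiplies area by a constant. Extend $f$ to the rest of the disc as the rotation by the angle $2\pi\alpha$. We obtain a $C^r$ pseudo-rotation.

To pass to $\Sigma$, extend this map to a slightly larger disc by rotating each added circle through an angle that decreases smoothly to zero. Embed the larger disc in $\Sigma$ by a chart that multiplies area by a constant, and extend by the identity. At every new periodic point the derivative of the return map is unipotent, so no periodic point is hyperbolic.

These operations decrease $\log\Gamma_n$ by at most a bounded amount, so the inequality persists for large $n$. Finally, $\Gamma_n>1$ for every $n$, since otherwise the growth sequence would be bounded. After decreasing the constant, the inequality therefore holds for all $n\ge1$.
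\end{proof}

\end{document}
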